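\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb{Z}}
\def\G{\Gamma}
\def\w{\omega}
\def\O{\Omega}
\def\FP{{\rm FP}}
\def\F{{\rm F}}
\def\val{{\rm val}}

\title{Subgroups of direct products and a universal Rips construction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
There is a single hyperbolic group $\G$ such that every finitely presented
group is the quotient of a subgroup of finite index in $\G$ by a finitely
generated normal subgroup. These subgroups of $\G$ can be chosen to embed in
the right-angled Artin group $A$ of the pentagon. Consequently, every group of
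type $\F_3$ is the common quotient of a finitely presented fibre product in
$A\times F_2$.
\end{abstract}

\section{Introduction}

A subdirect product $S\subset G_1\times G_2$ is the fibre product of $G_1$ and
$G_2$ over the {\em common quotient} $Q=G_1/L_1\cong G_2/L_2$, where
$L_i=S\cap G_i$. Suppose that $S$ is finitely presented and that both $L_i$
are non-trivial. Baumslag and Roseblade \cite{BR} proved that $Q$ must be
finite if the $G_i$ are non-abelian free groups, and Bridson and Howie
\cite{BH} proved the same for non-abelian limit groups. The theory for
arbitrarily many limit groups was developed in \cite{BHMS1,BHMS2}, and its
higher finiteness properties were recently settled by Cohen and Shusterman
\cite{CS}.

How far does this rigidity extend? Right-angled Artin groups have been the
main testing ground. Casals-Ruiz and Lopez de Gamiz Zearra \cite{CL} showed
that finitely presented subgroups of a product of two coherent $2$-dimensional
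ones have solvable conjugacy and membership problems. Bridson \cite{B} showed
that both problems can be unsolvable in a product of two right-angled Artin
groups that are sufficiently complicated.

The contrast is governed by finitely generated normal subgroups. In a
non-abelian limit group these are trivial or of finite index. On the other
hand, Rips \cite{rips} wrote an arbitrary finitely presented group $Q$ as
$G/N$ with $G$ hyperbolic and $N$ finitely generated, and Haglund and Wise
\cite{HW} arranged that $G$ virtually embeds in some right-angled Artin group.
In these constructions $G$ is built to order for each $Q$. For a group that is
given in advance, the virtual fibring theorems of Agol \cite{agol},
Jankiewicz, Norin and Wise \cite{JNW} and Kielak \cite{kielak} provide
finitely generated normal subgroups only with cyclic quotient.

We shall prove that one classical group does the work for all $Q$ at once.
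With indices modulo $p$, let
$$\G_{p,q}=\<s_1,\dots,s_p\mid s_j^q,\ [s_j,s_{j+1}]\>,\qquad
A_p=\<a_1,\dots,a_p\mid [a_j,a_{j+1}]\>.$$
For $p\ge5$, Bourdon's group $\G_{p,q}$ is hyperbolic. The group $A_p$ is the
right-angled Artin group of the cycle of length $p$.

\begin{theorem}\label{main}
Let $p\ge6$ and $q\ge100p$. For every finitely presented group $Q$ there is a
short exact sequence
$$1\to N\to G\to Q\to1$$
in which $G$ is a torsion-free subgroup of finite index in $\G_{p,q}$ and $N$
is infinite and finitely generated. Moreover, $G$ embeds in $A_p$.
\end{theorem}

Thus $\G_{6,600}$ virtually fibres, in the algebraic sense, over every
finitely presented group. We know of no earlier example of a group with this
property. The bound on $q$ is optimal up to the constant: the conclusion fails
when $3\le q\le p-2$ (section \ref{last}).

\begin{cor}\label{ambient}
Each of the following groups contains, for every finitely presented group $Q$,
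a hyperbolic subgroup that maps onto $Q$ with finitely generated kernel:
\begin{enumerate}
\item $A_n$, for any $n\ge5$;
\item the braid group on four strands;
\item $O(f,\Z)$, for a certain integral quadratic form $f$ of signature
$(3593,1)$.
\end{enumerate}
\end{cor}

The first item is sharp, since hyperbolic subgroups of $A_4=F_2\times F_2$
are free \cite{BR}. The last gives a Rips construction for discrete groups of
isometries of a fixed real hyperbolic space.

For direct products, we can say exactly what replaces the finite quotient in
the theorem of Bridson and Howie, even when one factor is kept free.

\begin{theorem}\label{products}
Let $\Lambda$ be $A_n$ with $n\ge5$, or $\G_{p,q}$ with $p\ge6$ and
$q\ge100p$. A group $Q$ is of type $\F_3$ if and only if it is the common
quotient of a finitely presented subdirect product $S\subset G\times F$ that
meets both factors non-trivially, where $G$ is a finitely presented subgroup
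of $\Lambda$ and $F$ is a finitely generated free group.
\end{theorem}

\begin{cor}\label{decision}
For such $\Lambda$, the group $\Lambda\times F_2$ has a finitely presented
subgroup whose conjugacy and membership problems are both unsolvable.
\end{cor}

The closest earlier result on the groups $A_n$ is due to Kazachkov \cite{kaz},
who recently proved that for $n\ge5$ they contain finitely generated free
subgroups with unsolvable membership problem. The unsolvability of membership
in $A_n$ follows again from Corollary \ref{ambient}, but it is his theorem.
Combining \cite{HW} with an embedding theorem, in the manner of
\cite[Proposition 7.2]{AM}, also gives arbitrary quotients inside some large
right-angled Artin group, but the resulting extensions need not be finitely
presented.

Our proof exploits the abundance of lattices in Bourdon's building. We
assemble a compact quotient of the building from labelled polygons, so that it
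maps to a complex with fundamental group $Q$ and the kernel is finitely
generated. Haglund's commensurability theorem then moves a subgroup of finite
index into $\G_{p,q}$. This may shrink $Q$, and we recover the whole of $Q$ by
cutting and regluing. The last section discusses the range of parameters that
remains open.

\section{Bourdon's buildings and their quotients}

Throughout sections 2 to 5 we assume that $p\ge6$ and $q\ge3$.

\subsection{Polygonal complexes}

A {\em $(p,q)$-complex} is a finite $2$-complex whose vertices and edges have
{\em types} in $\Z/p$, subject to the following rules. An edge of type $j$
runs from a vertex of type $j-1$ to a vertex of type $j$. Each $2$-cell, or
{\em polygon}, is attached along a path $e_1\dots e_p$ with $e_j$ of type $j$.
At a vertex of type $j$ there are $q$ edges of type $j$ and $q$ of type $j+1$,
and each pair consisting of one of each lies in exactly one polygon.

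If the polygons are made regular, right-angled and hyperbolic, such a complex
is locally CAT$(-1)$. The universal cover of each component is Bourdon's
building $I_{p,q}$ \cite[Proposition 2.2.1]{bourdon}.

The group $\G_{p,q}$ acts on $I_{p,q}$, simply transitively on polygons.
Accordingly, a finite right $\G_{p,q}$-set on which each $\<s_j,s_{j+1}\>$
acts freely is the set of polygons of a $(p,q)$-complex. Its edges of type $j$
are the $\<s_j\>$-orbits, and its vertices of type $j$ are the
$\<s_j,s_{j+1}\>$-orbits. Equivariant maps induce coverings. If the action is
transitive, the fundamental group is the stabiliser of a polygon.

We need the following result of Haglund \cite[Theorem 1.1]{haglund}.

\begin{theorem}\label{hag}
For $p\ge6$, any two uniform lattices in ${\rm Aut}(I_{p,q})$ have conjugate
subgroups of finite index.
\end{theorem}

\subsection{Sheetings}

A {\em sheeting} of a $(p,q)$-complex is a family of functions $h_j$
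$(j\in\Z/p)$ from its polygons to $\{1,\dots,q\}$ such that $h_j$ is bijective
on the polygons containing any given edge of type $j$, and constant on the
polygons containing any given edge of type $j\pm1$. This is a concrete form of
Haglund's condition of trivial holonomy. Sheetings pull back to covers.

\begin{lemma}\label{sheet}
If a connected $(p,q)$-complex $Y$ has a sheeting, then $\pi_1Y$ is isomorphic
to a subgroup of finite index in $\G_{p,q}$, and it embeds in $A_p$.
\end{lemma}

\begin{proof}
The pair $(h_j,h_{j+1})$ identifies the polygons at a vertex of type $j$ with
$\{1,\dots,q\}^2$, and the edges at that vertex with the rows and columns. Let
$s_j$ move each polygon about its edge of type $j$, increasing $h_j$ by $1$
modulo $q$. This defines a transitive action of $\G_{p,q}$ whose associated
complex is $Y$, which proves the first assertion.

For the second, form a square complex $X$ whose vertices are the polygons of
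$Y$. Draw an edge labelled $a_j$ from $\w$ to $\w s_j$ whenever $h_j(\w)<q$,
and fill in the squares of the grid at each vertex of $Y$. Then $X$ is glued
from contractible pieces (points, segments and grids) according to the face
poset of the regular cell complex $Y$, so it is homotopy equivalent to $Y$.
The labels define an immersion of $X$ into the Salvetti complex of $A_p$. Two
edges at a vertex of $X$ with labels $a_j$ and $a_{j+1}$ always span a square,
so this immersion is a local isometry. It is therefore $\pi_1$-injective
\cite[II.4.14]{BHa}.
\end{proof}

\begin{remark}
The first paragraph works equally well if $\<s_j\>$ is replaced by any group
of order $q$. So in Theorem \ref{main} we may use any graph product of groups
of order $q$ over the $p$-cycle. Taking $(\Z/2)^{10}$ over the hexagon gives a
hyperbolic right-angled Coxeter group with the stated property.
\end{remark}

\begin{lemma}\label{virtual}
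Every connected $(p,q)$-complex has a finite regular cover with a sheeting.
\end{lemma}

\begin{proof}
The complex associated to the $\G_{p,q}$-set $(\Z/q)^p$ has a sheeting, given
by the coordinates. By Theorem \ref{hag} it shares a finite cover with the
given complex. The two typings of this cover are each determined by their
restriction to one polygon, so they differ by a dihedral permutation of types.
Such a permutation takes sheetings to sheetings. Now pass to a regular cover.
\end{proof}

\subsection{Tracks}

Let $i$ and $j$ be distinct, non-consecutive types. In each polygon draw a
chord joining the midpoints of the edges of types $i$ and $j$. The union of
these chords is the {\em $(i,j)$-track}. It is a $q$-regular bipartite graph
with a product neighbourhood, and we identify its edges with the polygons. If
the complex comes from a $\G_{p,q}$-set, the components of the track are the
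$\<s_i,s_j\>$-orbits.

\section{Some combinatorics}

This section supplies the polygons from which our complexes will be built.
From now on $q\ge100p$.

\subsection{Equitable colourings}

\begin{lemma}\label{konig}
Suppose that a finite set has two partitions, all of whose blocks have size
divisible by $k$. Then it can be coloured with $k$ colours so that, in each
block of either partition, all colours occur equally often.
\end{lemma}

\begin{proof}
Refine the partitions so that all blocks have size $k$. The elements of the
set are then the edges of a $k$-regular bipartite multigraph whose vertices
are the blocks. By K\"onig's theorem this graph is a disjoint union of $k$
perfect matchings.
\end{proof}

\subsection{Complexes of bounded geometry}

The next lemma is what makes $q$ independent of $Q$. A {\em triangle} is a
$2$-cell attached along a closed edge-path of length $3$. Loops and multiple
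edges are allowed, and incidences are counted with multiplicity.

\begin{lemma}\label{bounded}
Every finitely presented group is the fundamental group of a finite connected
$2$-complex $B$ whose $2$-cells are triangles, in which each vertex has
valence at most $16$ and each edge lies in at most $5$ triangles.
\end{lemma}

\begin{proof}
Take a presentation with relators $r_1,\dots,r_k$ of length $3$, not
necessarily reduced, where $k\ge1$. Let $\Theta$ be a line segment with one
vertex for each generator and a loop attached at each vertex. Cut each square
of $\Theta\times[1,k]$ along the diagonal that leaves its initial corner. At
this stage the valence is at most $4+2+4$.

For each $t$, attach a disc to $\Theta\times\{t\}$ along the path that
traverses the three loops spelling $r_t$ and travels between them directly
along the segment. This path uses each vertex and each edge at most three
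times. Triangulate the disc in a zigzag, so that each of its corners meets at
most two diagonals. This adds at most $6$ to any valence. An edge of
$\Theta\times\{t\}$ lies in at most $2+3$ triangles, and any other edge lies
in at most $4$.
\end{proof}

\subsection{A balanced family of words}

Fix such a complex $B$. A {\em letter} is either an oriented edge $x$ of $B$,
whose reverse is written $\bar x$, or a {\em blank} $o_b$, which stands for
the constant path at a vertex $b$. We omit the subscript when the context
determines it. Give the letters the weights
$$m(x)=4,\qquad m(o_b)=M_b:=q-4\,\val(b).$$
The letters that start at any given vertex have total weight $q$, as do those
that end there. A {\em word} is a closed path $\w=\w_1\dots\w_p$ of $p$
letters, indexed modulo $p$. It is a {\em turn to $x$ at $j$} if
$(\w_{j-1},\w_j,\w_{j+1})=(\bar x,o,x)$ and its other letters are blank.

\begin{lemma}\label{words}
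There is a finite family $\O$ of words, with repetitions, each null-homotopic
in $B$, that has the following properties for every $j$.
\begin{enumerate}
\item If the letter $a'$ starts where $a$ ends, exactly $m(a)m(a')$ members of
$\O$ have $(\w_j,\w_{j+1})=(a,a')$.
\item If $(\w_j,\w_{j+1})=(x,\bar x)$, the other letters of $\w$ are blank.
\item For each oriented edge $x$, at least $q+4$ members are turns to $x$ at
$j$.
\item For each vertex $b$, at least $M_b$ members consist entirely of $o_b$.
\item The boundary of each triangle is spelled by the non-blank letters of
some member.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with the following list.
\begin{center}
\begin{tabular}{llc}
word & taken for each & multiplicity\\ \hline
$x\,\bar x\,o^{p-2}$ & oriented edge $x$ & $16$\\
$x\,y\,o\,\bar y\,\bar x\,o^{p-5}$ & edge-path $xy$ with $y\ne\bar x$ & $8$\\
$x\,o\,y\,o\,z\,o^{p-5}$ & oriented triangle, with boundary $xyz$ & $2$
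\end{tabular}
\end{center}
Here each triangle is taken with both orientations. Let $c_x$ be the number of
occurrences of $x$ in the list. It is even, it equals $c_{\bar x}$, and it is
at most $32+8\cdot60+10=522$. For each $x$, add $2q-c_x/2\ge q+4$ copies of
$\bar x\,o\,x\,o^{p-3}$. Now each oriented edge occurs exactly $4q$ times.

We count cyclic occurrences of two-letter subwords in the enlarged list. The
subword $x\bar x$ occurs $16$ times, all in the first row. If $xy$ is an
edge-path with $y\ne\bar x$, it occurs $8$ times in the words for $xy$ and $8$
times in the words for $\bar y\bar x$. (As $p\ge6$, no further adjacencies
arise between the two ends of a word.) So if $x$ ends at $b$, the subword
$x\,o_b$ occurs $4q-16\,\val(b)=4M_b$ times. The same holds for $o_b\,x$ if
$x$ starts at $b$.

Any listed word that contains $o_b$ also contains an edge starting at $b$, so
there are at most $64q$ such words. Hence the number $n_b$ of cyclic
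occurrences of $o_bo_b$ is at most $64pq$. Since $q\ge100p\ge600$,
$$M_b^2-M_b\ge(q-65)^2\ge0.79\,q^2\ge n_b.$$
Let $\O$ consist of all $p$ rotations of each entry of the list, together with
$M_b^2-n_b\ge M_b$ copies of $o_b^p$ for each $b$. The counts above give (1),
and the remaining properties are visible from the list.
\end{proof}

\section{The main argument}

Let $Q$ be finitely presented. Choose $B$ with $\pi_1B=Q$ as in Lemma
\ref{bounded}, and $\O$ as in Lemma \ref{words}.

\subsection{Gluing the polygons}

For each $j\in\Z/p$ and each letter $a$, take a set $E_j(a)$ with $m(a)$
elements, these sets being disjoint. They will be the edges of our complex,
and we must decide which edges bound each word.

\begin{prop}\label{glue}
One can choose $e_j(\w)\in E_j(\w_j)$, for all $\w\in\O$ and $j\in\Z/p$, so
that the following hold.
\begin{enumerate}
\item[(a)] If $a'$ starts where $a$ ends, each element of
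$E_j(a)\times E_{j+1}(a')$ equals $(e_j(\w),e_{j+1}(\w))$ for exactly one
$\w$.
\item[(b)] If $j\ne p$ and the edge $x$ starts at $b$, each $f\in E_j(o_b)$
equals $e_j(\w)$ for some $\w$ that is a turn to $x$ at $j$.
\item[(c)] For each $b$ there is $\varepsilon_b\in E_1(o_b)$ with this
property: if $j\in\{3,p\}$, each $f\in E_j(o_b)$ equals $e_j(\w)$ for some
entirely blank word $\w$ with $e_1(\w)=\varepsilon_b$.
\end{enumerate}
\end{prop}

\begin{proof}
We define $e_1,\dots,e_p$ in turn. At step $j$, for each letter $a$, we colour
the set $U=\{\w:\w_j=a\}$ by the elements of $E_j(a)$, using Lemma \ref{konig}
and the following two partitions. The {\em left} partition is by the value of
$e_{j-1}$, or by the letter $\w_p$ if $j=1$. The {\em right} partition is by
the letter $\w_{j+1}$, or by the value of $e_1$ if $j=p$.

A block determined by a letter $a'$ has size $m(a)m(a')$, and in an equitable
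colouring each colour occurs in it $m(a')$ times. By this observation, applied
at the earlier steps, a block determined by a value of $e_{j-1}$ or $e_1$ has
size exactly $m(a)$. So the lemma applies at every step, and each colour
occurs exactly once in each block of the latter kind. This gives (a).

To obtain (b) and (c) we make three adjustments when $a=o_b$. Fix a set
$S_b\subset\O$ of $M_b$ copies of $o_b^p$.

First, at step $1$, give one colour $\varepsilon_b$ to the words of $S_b$ and,
for each edge $x$ starting at $b$, to four turns to $x$ at $1$. This uses
exactly $m(a')$ words from each left or right block determined by a letter
$a'$. The remaining words are coloured with the other $M_b-1$ colours, by
Lemma \ref{konig}.

Second, at each step $j\ne p$, let $k$ be the number of colours being
distributed by that lemma. For each edge $x$ starting at $b$, refine the right
partition by making $k$ uncoloured turns to $x$ at $j$ into a separate block.
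Lemma \ref{words}(3) provides enough of them.

Third, at step $3$, also make $S_b$ a separate block of the right partition.

These refinements preserve divisibility, and a colouring that is equitable for
a refinement is equitable for the original partition. Each new block receives
every colour being distributed. Together with the choice of $\varepsilon_b$,
this proves (b), and (c) for $j=3$. Finally, if $f\in E_p(o_b)$, then (a)
gives a word with $e_p(\w)=f$ and $e_1(\w)=\varepsilon_b$. Since $\w_p$ is
blank, this word lies in $S_b$.
\end{proof}

Define a complex $Y$ as follows. It has a vertex $(b,j)$ of type $j$ for each
vertex $b$ of $B$ and each $j$. If the letter $a$ runs from $b$ to $b'$, each
element of $E_j(a)$ is an edge from $(b,j-1)$ to $(b',j)$. For each $\w\in\O$
a polygon is attached along $e_1(\w)\dots e_p(\w)$.

By (a) and the choice of weights, $Y$ is a $(p,q)$-complex, and it is
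connected because $B$ is. Since the words are null-homotopic, sending the
edges in $E_j(a)$ to $a$ extends to a map $\lambda:Y\to B$.

\subsection{The kernel is finitely generated}

Let $Y_b$ be the subgraph of $Y$ formed by the blank edges over $b$. It is
finite and connected, and it contains all the vertices $(b,j)$. Let $K_b$ be
the image of $\pi_1(Y_b,(b,p))$ in $\pi_1(Y,(b,p))$. The next argument is in
the spirit of the Morse theory of Bestvina and Brady \cite{BB}, with one
descending link for each direction in $B$.

\begin{prop}\label{kernel}
The map $\lambda_*:\pi_1(Y,(b,p))\to\pi_1(B,b)$ is surjective with kernel
$K_b$. This kernel is infinite and finitely generated.
\end{prop}

\begin{proof}
Write $\mathcal K_b$ for the set of homotopy classes in $Y$ of edge-paths in
$Y_b$. Let $x$ be an oriented edge of $B$ from $b$ to $b'$. An {\em $x$-edge}
is an oriented edge of $Y$ that maps to $x$. Thus the $x$-edges that end at
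$(b',j)$ are the elements of $E_j(x)$ and the reverses of the elements of
$E_{j+1}(\bar x)$.

\smallskip\noindent{\em Claim:} if $u$ and $u'$ are $x$-edges and
$k\in\mathcal K_{b'}$ runs from the end of $u$ to the end of $u'$, then
$uku'^{-1}\in\mathcal K_b$.

\smallskip
Suppose first that $k$ is trivial. Any $e\in E_j(x)$ and
$e'\in E_{j+1}(\bar x)$ lie in a common polygon, whose other edges are blank
by Lemma \ref{words}(2). So $ee'\in\mathcal K_b$. As both sets of edges are
non-empty, any two $x$-edges with the same endpoint differ by left
multiplication by an element of $\mathcal K_b$.

It follows that for a given $k$ it suffices to check one pair $u,u'$, and that
the classes $k$ satisfying the claim are closed under composition and
inversion. If $k$ is a blank edge of type $j\ne p$, Proposition \ref{glue}(b)
places it in a turn to $\bar x$ at $j$. That polygon provides the required
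pair. If $k$ is a blank edge of type $p$, then by Proposition \ref{glue}(c) it
is homotopic to a path of blank edges of the other types. This proves the
claim.

\smallskip
For each $x$, choose a path $t_x$ from $(b,p)$ to $(b',p)$ that consists of
one $x$-edge and some blank edges, with $t_{\bar x}=t_x^{-1}$. By the claim,
every such path lies in $K_bt_x$. Applying the claim to both $x$ and $\bar x$,
we also have $t_xK_{b'}t_x^{-1}=K_b$.

Hence an edge-loop at $(b,p)$ whose non-blank edges spell $x_1\dots x_n$ lies
in $K_b\,t_{x_1}\cdots t_{x_n}$. Therefore $K_b$ is normal, and $x\mapsto t_x$
induces a surjection from $\pi_1(B^{(1)},b)$ to $\pi_1(Y,(b,p))/K_b$. If $xyz$
bounds a triangle based at $b''$, then $t_xt_yt_z\in K_{b''}$ by Lemma
\ref{words}(5). So the surjection factors through $\pi_1(B,b)$. Since
$K_b\subset\ker\lambda_*$ and $\lambda(t_x)=x$, the resulting map is inverse
to the one induced by $\lambda_*$.

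The group $K_b$ is finitely generated because $Y_b$ is finite. Two distinct
edges of $E_1(o_b)$ form a closed local geodesic, so $K_b$ is infinite.
\end{proof}

\begin{lemma}\label{track}
Some component $T$ of the $(1,3)$-track of $Y$ satisfies
$\lambda_*(\pi_1T)=\pi_1B$.
\end{lemma}

\begin{proof}
Let $x$ be an edge from $b$ to $b'$. By Proposition \ref{glue}(b),
$\varepsilon_b$ lies in a turn to $x$ at $1$. The chord of this polygon runs
from $\varepsilon_b$ to some $f\in E_3(o_{b'})$, and its image in $B$ is
homotopic to $x$. By Proposition \ref{glue}(c), the chord of an entirely blank
polygon runs from $f$ to $\varepsilon_{b'}$. So the midpoints of all the
$\varepsilon_b$ lie in one component of the track, and every edge-loop in $B$
is homotopic to the image of a loop in that component.
\end{proof}

\subsection{Subgroups of finite index}

Lemma \ref{virtual} would now prove Theorem \ref{main} with $Q$ replaced by
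some subgroup of finite index. The following proposition removes this loss.
Its auxiliary cover is a simple instance of the canonical retractions of
Haglund and Wise \cite{HW}.

\begin{prop}\label{reglue}
Let $Y$ be a connected $(p,q)$-complex and $T$ a component of its
$(1,3)$-track. Let $\phi:\pi_1Y\to Q$ be a homomorphism to a finitely
generated group, with $\phi(\pi_1T)=Q$. Then $Y$ has a connected finite cover
$Y'$ that admits a sheeting and satisfies $\phi(\pi_1Y')=Q$.
\end{prop}

\begin{proof}
Let $g_1,\dots,g_r$ generate $Q$, where $r\ge1$. Let $Y_1\to Y$ be a connected
finite regular cover with a sheeting $(h_j)$. As in Lemma \ref{sheet},
$\G_{p,q}$ acts on its set of polygons $\O_1$. Choose a component $T_1$ of the
preimage of $T$, and let $C\subset\O_1$ be its set of edges. The covering
$T_1\to T$ is regular; call its deck group $\Delta$. Fix $c_0\in C$ and a
point $y_1$ inside the chord $c_0$. We use the image $y\in T$ of $y_1$ as
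basepoint.

\smallskip\noindent{\em Step 1: an auxiliary cover.}
Let $R$ be the component of the $(2,4)$-track of $Y_1$ containing $c_0$. By
K\"onig's theorem every edge of $R$ lies on a cycle, so deleting $c_0$ leaves
a connected graph. That graph still contains a cycle, as $q\ge3$. Hence $R$
has an $r$-fold cyclic cover $\widetilde R$ that remains connected when all
the lifts $d_1,\dots,d_r$ of $c_0$ are deleted. Let $D$ be the edge set of
$\widetilde R$, and write $\hat d$ for the image in $R$ of $d\in D$. The
actions of $s_2$ and $s_4$ lift to $D$.

Let the $s_j$ with $j\ne2,4$ act trivially on $D$. Let $s_1$ and $s_3$ act on
$C$ as they do in $\O_1$, and let the other generators act trivially on $C$.
These are actions of $\G_{p,q}$. The diagonal action on
$\O_1\times C\times D$ defines a finite cover $Y_2\to Y_1$, possibly
disconnected. For each $i$, the polygons $(c,c,d_i)$ with $c\in C$ form a
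component $T^i$ of the $(1,3)$-track of $Y_2$, and $T^i$ maps isomorphically
to $T_1$.

Cut $Y_2$ open along $T^1,\dots,T^r$. The polygons $(\hat d,c_0,d)$ with
$d\in D$ form a copy of $\widetilde R$ in the $(2,4)$-track of $Y_2$. This
copy crosses each $T^i$ exactly once, in its edge $d_i$. By the choice of
$\widetilde R$, both sides of every $T^i$ therefore lie in a single component
$Z$ of the cut complex.

\smallskip\noindent{\em Step 2: changing the sheeting.}
For $j=1,3$, choose a function $k_j$ from the polygons of $Y$ to
$\{1,\dots,q\}$ that is bijective around each edge of type $j$, and pull it
back to $Y_1$. For each $\<s_j\>$-orbit $O\subset C$ there is a permutation
$\sigma_O$ with $\sigma_O\circ h_j=k_j$ on $O$. On $Y_2$ define
$$h'_j(\w,c,d)=\sigma_{c\<s_j\>}(h_j(\w))\quad(j=1,3),\qquad
h'_j(\w,c,d)=h_j(\w)\quad(j\ne1,3).$$
For $j=1,3$ the generators $s_{j\pm1}$ act trivially on $C$, so the orbit
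$c\<s_j\>$ is constant around edges of types $j-1$, $j$ and $j+1$. Thus
$(h'_j)$ is a sheeting of $Y_2$. Moreover $h'_j(c,c,d_i)=k_j(c)$ for $j=1,3$.
So $h'_1$ and $h'_3$ are $\Delta$-invariant on each $T^i$.

\smallskip\noindent{\em Step 3: regluing.}
Choose any $\delta_1,\dots,\delta_r\in\Delta$, and close up $Z$ by gluing the
two sides of $T^i$ together via $\delta_i$. The $\delta_i$ cover the identity
of $T$, so the result $Y'$ is a connected finite cover of $Y$.

The $(1,3)$-chord divides each polygon into a {\em positive} part, containing
the edge of type $2$, and a {\em negative} part. Each polygon of $Y'$ consists
of a positive part and a negative part of polygons of $Y_2$. By Step 2, the
two parts carry the same values of $h'_1$ and $h'_3$, and we give the polygon
these values. We give it the value of $h'_2$ from its positive part, and the
values of $h'_4,\dots,h'_p$ from its negative part.

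The conditions on $h'_2$ concern edges of types $1,2,3$, and they can be read
from the positive parts alone. Likewise the conditions on $h'_4,\dots,h'_p$
can be read from the negative parts. Each condition on $h'_1$ or $h'_3$ can be
read from one part or the other. All of them are therefore inherited from
$Y_2$, and $Y'$ has a sheeting.

\smallskip\noindent{\em Step 4: choosing the $\delta_i$.}
Let $y_i^\pm\in Z$ be the copies of $y_1$ on the two sides of $T^i$. Choose
paths in $Z$ from $y_1^+$ to $y_i^+$ and from $y_i^-$ to $y_1^+$. They project
to loops $\alpha_i$ and $\beta_i$ at $y$. Since $\phi(\pi_1T)=Q$, there is a
loop $\gamma_i$ in $T$ with $\phi(\alpha_i\gamma_i\beta_i)=g_i$.

Lift $\gamma_i$ to the positive side of $T^i$, starting at $y_i^+$. As
$T_1\to T$ is regular, we can choose $\delta_i$ so that the endpoint of this
lift is glued to $y_i^-$. Then each $\alpha_i\gamma_i\beta_i$ lifts to a loop
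in $Y'$ based at $y_1^+$, and so $\phi(\pi_1Y')=Q$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

By Lemma \ref{track}, Proposition \ref{reglue} applies to the complex $Y$ of
subsection 4.1, with $\phi=\lambda_*$. Let $Y'$ be the resulting cover and put
$G=\pi_1Y'$. Then $G$ maps onto $Q$. The kernel $N$ has finite index in
$\ker\lambda_*$, so it is infinite and finitely generated by Proposition
\ref{kernel}. By Lemma \ref{sheet}, $G$ has finite index in $\G_{p,q}$ and
embeds in $A_p$. In particular it is torsion-free. \hfill$\square$

\section{Ambient groups and direct products}

\subsection{Proof of Corollary \ref{ambient}}

For $A_n$ with $n\ge6$, take $p=n$ in Theorem \ref{main}. The group $A_6$
embeds in $A_5$ \cite{KK}, and $A_5$ embeds in the braid group on four strands
\cite{JS}. For the last item it suffices to put $q=600$ in the following
lemma. (Bourdon \cite{bourdon2} gave real hyperbolic representations of
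$\G_{p,q}$ for $p\ge2q$, but we need the opposite range.)

\begin{lemma}
The group $\G_{6,q}$ embeds in $O(f,\Z)$ for an integral quadratic form $f$ of
signature $(6q-7,1)$.
\end{lemma}

\begin{proof}
Let $W$ be the Coxeter group with generators $r_{j,i}$, for $j\in\Z/6$ and
$1\le i<q$, defined as follows. For fixed $j$, the $r_{j,i}$ are the standard
generators of a symmetric group $\Sigma_j$ of degree $q$. Generators with
different $j$ commute, except that $r_{j,1}r_{j',1}$ has infinite order when
$j$ and $j'$ are not consecutive.

Let $\Sigma_j^\circ=\<r_{j,i}:i\ge2\>$, a point stabiliser in $\Sigma_j$. Then
$W$ is the direct limit of a hexagon of groups. Its face group is
$\prod_j\Sigma_j^\circ$. The $j$-th factor is enlarged to $\Sigma_j$ on the
$j$-th side and at both ends of that side. The links are complete bipartite,
so the hexagon is developable \cite[II.12.28]{BHa}, with development
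$I_{6,q}$. Sending $s_j$ to a $q$-cycle in $\Sigma_j$ gives a homomorphism
$\G_{6,q}\to W$ and an equivariant map of buildings. This map is a covering,
hence an isomorphism, so the homomorphism is injective.

Now take the usual Gram matrix of $W$, but give the pair $r_{j,1},r_{j',1}$
the entry $-1$ if $j'=j\pm2$ and the entry $-3/2$ if $j'=j+3$. The associated
reflection representation is faithful \cite{vinberg}. It is integral, because
twice the matrix is integral.

The block indexed by the $r_{j,i}$ with $i\ge2$ is positive definite. Its
Schur complement is the circulant matrix with first row
$(a,0,-1,-\frac32,-1,0)$, where $a=q/(2q-2)$. The eigenvalues of this
circulant are $a-\frac72$ (once), $a+\frac52$ (twice) and $a-\frac12$ (three
times). Since $\frac12<a<1$, exactly one is negative and none is zero.
\end{proof}

\subsection{Proof of Theorem \ref{products}}

Suppose that $Q$ is of type $\F_3$. Theorem \ref{main} and the embedding of
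$A_6$ in $A_5$ give a torsion-free hyperbolic subgroup $G\subset\Lambda$ that
maps onto $Q$ with infinite, finitely generated kernel. Choose a finitely
generated free group $F$ that maps onto $Q$ with non-trivial kernel.

The Asymmetric 1-2-3 Theorem \cite{BHMS2} states that the fibre product of two
finitely presented groups over a quotient of type $\F_3$ is finitely
presented, provided that one of the two kernels is finitely generated. So the
fibre product $S\subset G\times F$ is as required.

The converse is a routine spectral sequence argument. Let $S\subset G\times F$
be as in the statement, and put $N=S\cap G$. Miller \cite{miller} proved that
if a finitely presented subgroup of $G\times F$ meets the free factor
non-trivially, then its intersection with $G$ is finitely generated. Hence $N$
is finitely generated and $Q$ is finitely presented. It remains to show that
$Q$ is of type $\FP_3$. Note that $G$ is of type $\FP_\infty$, being finitely
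presented and of virtual cohomological dimension at most $2$.

A group is of type $\FP_n$ if and only if its cohomology in degrees at most
$n$ takes direct systems of modules with limit zero to direct systems with
limit zero \cite[Theorem 1.3]{bieri}. Let $(M_i)$ be such a system of
$Q$-modules, and consider the direct limit of the Lyndon--Hochschild--Serre
spectral sequences for $1\to N\to G\to Q\to1$.

The term $E_2^{1,1}=\varinjlim H^1(Q,H^1(N,M_i))$ vanishes, because $N$ and
$Q$ are finitely generated. Since $S/N\cong F$ is free, $H^2(S,M_i)$ maps onto
$H^2(N,M_i)^F=H^2(N,M_i)^Q$. As $S$ is of type $\FP_2$, it follows that
$E_2^{0,2}$ vanishes too. So $E_2^{3,0}=\varinjlim H^3(Q,M_i)$ injects into
$\varinjlim H^3(G,M_i)=0$. \hfill$\square$

\subsection{Proof of Corollary \ref{decision}}

We follow the method of \cite{BBMS}. Collins and Miller \cite{CM} constructed
a group $Q$ with a finite aspherical presentation and an unsolvable word
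problem. Form $S\subset G\times F$ as in the previous subsection, and embed
$F$ in $F_2$. For $w\in F$ we have $(1,w)\in S$ if and only if $w$ is trivial
in $Q$. So the membership problem for $S$ is unsolvable.

Choose non-trivial elements $a\in S\cap G$ and $b\in S\cap F$. Their
centralisers in $G$ and $F$ are cyclic, and so map trivially to the
torsion-free group $Q$. Hence $(a,b)$ and $(a,wbw^{-1})$ are conjugate in $S$
if and only if $w$ is trivial in $Q$. Both elements lie in $S$, and words for
them in the generators of $S$ can be found by enumeration. So the conjugacy
problem in $S$ is unsolvable. \hfill$\square$

\section{The natural conjecture for small thickness}\label{last}

Some lower bound on $q$ is needed in Theorem \ref{main}. A $(p,q)$-complex
with $n$ polygons has Euler characteristic $n(1-p/q+p/q^2)$. For $q\ge3$ this
is negative when $q\le p-2$ and positive when $q\ge p-1$. In the first case
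$\G_{p,q}$ has positive first $\ell^2$-Betti number. By a theorem of Gaboriau
\cite{gab}, none of its subgroups of finite index then has an infinite,
finitely generated normal subgroup of infinite index. In this respect such
groups behave like limit groups. We expect that there is no intermediate
behaviour.

\begin{conjecture}
Let $p\ge5$ and $q\ge p-1$. Then every finitely presented group is the
quotient of a subgroup of finite index in $\G_{p,q}$ by a finitely generated
normal subgroup.
\end{conjecture}

Our argument does not reach this range. It needs six sides to separate the two
halves of the word $xy\,o\,\bar y\bar x$, and it needs most edges to be blank
in order to balance the counts in Lemma \ref{words}.

It would also be interesting to know whether a lattice in $O(n,1)$, for some
$n\ge4$, can have the property in Theorem \ref{main}. The groups of Corollary
\ref{ambient}(3) have infinite covolume. Our construction depends on the
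freedom to reassemble the polygons of a building into new lattices, and we do
not know a substitute for this in a hyperbolic manifold.

\begin{thebibliography}{99}

\bibitem{agol} I. Agol, {\em The virtual Haken conjecture}, Doc. Math. 18
(2013), 1045--1087.

\bibitem{AM} Y. Antol\'\i n and A. Minasyan, {\em Tits alternatives for graph
products}, arXiv:1111.2448.

\bibitem{BBMS} G. Baumslag, M. R. Bridson, C. F. Miller III and H. Short,
{\em Fibre products, non-positive curvature, and decision problems}, Comment.
Math. Helv. 75 (2000), 457--477.

\bibitem{BR} G. Baumslag and J. E. Roseblade, {\em Subgroups of direct
products of free groups}, J. London Math. Soc. (2) 30 (1984), 44--52.

\bibitem{BB} M. Bestvina and N. Brady, {\em Morse theory and finiteness
properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem{bieri} R. Bieri, {\em Homological dimension of discrete groups},
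Queen Mary College Mathematics Notes, 1976.

\bibitem{bourdon} M. Bourdon, {\em Immeubles hyperboliques, dimension conforme
et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997), 245--268.

\bibitem{bourdon2} M. Bourdon, {\em Sur la dimension de Hausdorff de
l'ensemble limite d'une famille de sous-groupes convexes co-compacts}, C. R.
Acad. Sci. Paris S\'er. I Math. 325 (1997).

\bibitem{B} M. R. Bridson, {\em On the subgroups of right-angled Artin groups
and mapping class groups}, Math. Res. Lett. 20 (2013), 203--212.

\bibitem{BHa} M. R. Bridson and A. Haefliger, {\em Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem{BH} M. R. Bridson and J. Howie, {\em Subgroups of direct products of
two limit groups}, Math. Res. Lett. 14 (2007), 547--558.

\bibitem{BHMS1} M. R. Bridson, J. Howie, C. F. Miller III and H. Short,
{\em Subgroups of direct products of limit groups}, Ann. of Math. 170 (2009),
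1447--1467.

\bibitem{BHMS2} M. R. Bridson, J. Howie, C. F. Miller III and H. Short,
{\em On the finite presentation of subdirect products and the nature of
residually free groups}, Amer. J. Math. 135 (2013), 891--933.

\bibitem{CL} M. Casals-Ruiz and J. Lopez de Gamiz Zearra, {\em Subgroups of
the direct product of graphs of groups with free abelian vertex groups},
arXiv:2010.10414.

\bibitem{CS} T. Cohen and M. Shusterman, {\em Virtual surjection and the
$n$-$(n+1)$-$(n+2)$ theorem for discrete groups}, arXiv:2607.18079.

\bibitem{CM} D. J. Collins and C. F. Miller III, {\em The word problem in
groups of cohomological dimension 2}, in: Groups St Andrews 1997 in Bath, I,
London Math. Soc. Lecture Note Ser. 260, 211--218.

\bibitem{gab} D. Gaboriau, {\em Invariants $\ell^2$ de relations
d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem{haglund} F. Haglund, {\em Commensurability and separability of
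quasiconvex subgroups}, Algebr. Geom. Topol. 6 (2006), 949--1024.

\bibitem{HW} F. Haglund and D. T. Wise, {\em Special cube complexes}, Geom.
Funct. Anal. 17 (2008), 1551--1620.

\bibitem{JNW} K. Jankiewicz, S. Norin and D. T. Wise, {\em Virtually fibering
right-angled Coxeter groups}, J. Inst. Math. Jussieu 20 (2021), 957--987.

\bibitem{JS} K. Jankiewicz and K. Schreve, {\em Right-angled Artin subgroups
of Artin groups}, arXiv:2010.06046.

\bibitem{kaz} I. Kazachkov, {\em The membership problem for right-angled Artin
groups and mapping class groups}, arXiv:2611.37215.

\bibitem{kielak} D. Kielak, {\em Residually finite rationally solvable groups
and virtual fibring}, J. Amer. Math. Soc. 33 (2020), 451--486.

\bibitem{KK} S. Kim and T. Koberda, {\em Embedability between right-angled
Artin groups}, Geom. Topol. 17 (2013), 493--530.

\bibitem{miller} C. F. Miller III, {\em Subgroups of direct products with a
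free group}, Q. J. Math. 53 (2002), 503--506.

\bibitem{rips} E. Rips, {\em Subgroups of small cancellation groups}, Bull.
London Math. Soc. 14 (1982), 45--47.

\bibitem{vinberg} \`E. B. Vinberg, {\em Discrete linear groups generated by
reflections}, Math. USSR Izv. 5 (1971), 1083--1119.

\end{thebibliography}

\end{document}
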